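\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{{\bf P}}
\def\E{{\bf E}}
\def\eps{\varepsilon}
\def\UU{{\cal U}}
\def\BB{{\cal B}}
\def\CC{{\cal C}}
\def\EE{{\cal E}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}

\title{\Large\bf Green function estimates and Martin boundary for
random walks on percolation clusters of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the Martin boundary of simple random walk on the infinite
clusters of Bernoulli bond percolation on a Cayley graph of a
non-elementary hyperbolic group. If the Gromov boundary is connected and
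has no local cut points, then for every $p$ above the uniqueness threshold
the Martin boundary of the infinite cluster is almost surely the Gromov
boundary. For an arbitrary non-elementary hyperbolic group and $p$ close to
one, the Martin boundary of each infinite cluster is its limit set. In both
cases all Martin boundary points are minimal.

The clusters have no spectral gap, so Ancona's theorem does not apply to
them. The main step is a two-sided Green function estimate which holds at a
positive density of points on all geodesic rays simultaneously.
\end{abstract}

\noindent{\bf AMS 2020 Mathematics Subject Classification}:
Primary: 60J50, 60K35; Secondary: 20F67, 31C35, 60K37.
\medskip

\noindent{\bf Keywords and phrases:} percolation, hyperbolic group, random
walk, Green function, Ancona inequality, Martin boundary, local uniqueness,
anchored expansion

\section{Introduction}

By a theorem of Ancona \cite{A}, the Martin boundary of simple random walk
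on a non-elementary hyperbolic group is the Gromov boundary. Benjamini,
Lyons and Schramm \cite{BLS} asked which potential-theoretic properties of
a Cayley graph are inherited by its infinite percolation clusters. We take
up this question for Ancona's theorem.

Let $\Gamma$ be a non-elementary hyperbolic group and $X$ a Cayley graph of
$\Gamma$, with degree $\Delta$, identity $o$, distance $d$ and Gromov
boundary $\partial\Gamma$. We write $B(x,r)$ for a closed ball and for the
subgraph that it induces. Then $|B(x,r)|\le e^{vr}$ with
$v:=\log(\Delta+1)$. The Gromov product is
$(x|z)_y:=\frac12(d(x,y)+d(z,y)-d(x,z))$, and we fix $\delta\ge1$ such that
\begin{equation}\label{e:hyp}
(x|z)_y\ge\min\{(x|w)_y,(w|z)_y\}-\delta\qquad\mbox{for all }x,y,z,w .
\end{equation}
The graph $X$ is nonamenable: for some $\iota>0$, at least $\iota|U|$ edges
leave every finite vertex set $U$. Standard facts on hyperbolic groups can
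be found in \cite{BH}.

Attach independent uniform labels in $[0,1]$ to the edges, and let
$\omega_p$ consist of the edges with label at most $p$. These edges are
called open, and the components of $\omega_p$ are called clusters. Let
$p_c$ and $p_u$ be the thresholds for the existence and for the uniqueness
of an infinite cluster. For every $p>p_u$ there is almost surely exactly
one infinite cluster \cite{HP}, and $p_u<1$ if $\Gamma$ has one end
\cite{BB}. The limit set of an infinite cluster is the set of its
accumulation points in $\partial\Gamma$.

\begin{defn}
Let $G$ be the Green function of simple random walk on a transient cluster
$K$, and fix $x_0\in K$. The Martin compactification of $K$ is the smallest
compactification of the discrete set $K$ to which all the functions
$w\mapsto G(x,w)/G(x_0,w)$, $x\in K$, extend continuously. The added points
form the Martin boundary. Each of them defines a positive harmonic function
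$h$, and it is called minimal if every harmonic $f$ with $0\le f\le h$ is a
multiple of $h$.
\end{defn}

It is shown in \cite{BLS} that the walk on an infinite cluster of $X$ is
transient, has positive speed and admits non-constant bounded harmonic
functions. Hermon and Hutchcroft \cite{HH} proved that the infinite
clusters have anchored expansion for all $p>p_c$. Sakamoto \cite{S1,S2}
computed the dimension of the harmonic measure on $\partial\Gamma$ and
proved continuity in $p$ of the drift and the entropy. These results
describe typical trajectories, whereas the Martin boundary requires control
at every boundary point, including exceptional ones that depend on the
configuration. On ${\bf Z}^d$, positive harmonic functions on the
supercritical cluster are constant \cite{Ba}. Ancona's theorem has been
extended to walks with unbounded jumps \cite{Go}, and it has an analogue
for planar triangulations of bounded degree \cite{ABGN}. None of these
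results covers the clusters of $X$, which for $p<1$ contain arbitrarily
long paths of vertices of degree two and so have spectral radius one. To
our knowledge, their Martin boundary has not been identified for any
one-ended hyperbolic group and any $p\in(p_c,1)$.

We work under either of the following assumptions.
\begin{description}
\item{(A)} $\partial\Gamma$ is connected and has no local cut points, and
$p_u<p<1$.
\item{(B)} $p_*\le p<1$, where $p_*=p_*(X)\in(p_c,1)$ is fixed in the proof
of Theorem \ref{t:good}.
\end{description}
By \cite{Bo}, the condition on $\partial\Gamma$ in (A) holds if $\Gamma$ is
one-ended, is not virtually Fuchsian and does not split over a virtually
cyclic subgroup. It holds in particular for cocompact lattices of real
hyperbolic space of dimension at least three.

Our main result (Theorem \ref{t:martin}) is that under (A) or (B), almost
surely, the Martin compactification of every infinite cluster is its
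closure in $X\cup\partial\Gamma$, and all boundary points are minimal.
Under (A) the Martin boundary is thus the whole of $\partial\Gamma$
(Corollary \ref{c:all}). We do not treat parameters outside (A) and (B).
In particular, if $\partial\Gamma$ has local cut points we obtain the
result only for $p$ close to one.

We first prove a local uniqueness estimate under (A). We then show that
every geodesic ray from $o$ has a positive density of good points, around
which the clusters are controlled at all scales. At a good point we prove
Ancona's two-sided estimate for $G$, and this estimate determines the
Martin boundary.

The constants $\Delta$, $v$, $\delta$, $\iota$, $L$, $M$, $\alpha_0$,
$\alpha$, $\eta$ and $k_0$ keep their values once they are chosen. The
letters $c,c_1,c_2,\dots$ denote positive deterministic constants whose
values may differ between occurrences.

\section{Local uniqueness above the uniqueness threshold}

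The aim of this section is to show that, under (A), large open subgraphs of
a ball are connected inside a ball of comparable radius, except on an event
of superexponentially small probability. We start with two lemmas that need
no assumption on $\partial\Gamma$. Let $K_o$ be the cluster of $o$ in
$\omega_p$.

\begin{thm}\label{t:HH} (Theorem 1.1 in \cite{HH})
For every $p>p_c$ there is $c>0$ such that
$\P(n\le|K_o|<\infty)\le e^{-cn}$ for all $n\ge1$.
\end{thm}

For a finite vertex set $U$, let $\partial U$ be the set of {\it open}
edges with exactly one endpoint in $U$, and put
$$
b(U):=|\partial U|+\#\{\mbox{components of }\omega_p
\mbox{ restricted to }U\}.
$$
Clearly $b(U\cup U')\le b(U)+b(U')$ and $b(\{x\})\le\Delta+1$. The next
lemma is a variant of Pete's argument in the appendix of \cite{CP}.

\begin{lemma}\label{l:iso}
For every $p\in(p_c,1)$ there is $\alpha_0\in(0,1)$ such that, almost
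surely, $b(U)\ge\alpha_0|U|$ for all but finitely many finite sets
$U\ni o$ that are connected in $X$. One value of $\alpha_0$ works for all
$p$ close enough to one.
\end{lemma}

\pf
Suppose $|U|=n$ and $b(U)<\alpha_0n$. By closing $\partial U$ and opening
edges between the components of $U$, we can make $U$ the cluster of $o$
while changing at most $\alpha_0n$ of the edges that touch $U$. There are
at most $(e\Delta/\alpha_0)^{\alpha_0n}$ choices for the changed edges.
Each change alters probabilities by a factor at most
$\lambda:=1/\min\{p,1-p\}$. Summing over $U$, we see that such a set exists
with probability at most
$(e\Delta\lambda/\alpha_0)^{\alpha_0n}\,\P(|K_o|=n)$. By Theorem \ref{t:HH}
this is summable if $\alpha_0$ is small, and the Borel--Cantelli lemma
applies.

There are at most $(e\Delta)^n$ connected sets of size $n$ containing $o$.
For each of them, half or more of the edges leaving it are closed with
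probability at most $2^{\Delta n}(1-p)^{\iota n/2}$. Hence
$\alpha_0=\min\{\iota,1\}/2$ works for all $p$ close to one.
\qed

For an integer $j\ge1$ put $s(j):=\exp(j^{2/3})$. A {\it $j$-seed} is a
finite connected subgraph of $\omega_p$ with at least $s(j)$ vertices.

\begin{lemma}\label{l:seed}
Let $q\in(p_c,1)$. There is $c>0$ such that, for all large $j$ and all
$p\ge q$, the ball $B(o,j-1)$ contains a $j$-seed with probability at least
$1-\exp(-e^{cj})$.
\end{lemma}

\pf
By monotonicity we may take $p=q$. Let $V_i$ be the ball of radius $i$
about $o$ in the graph $K_o$. If $K_o$ is infinite, Lemma \ref{l:iso} gives
$|V_{i+1}|\ge(1+\alpha_0/(2\Delta))|V_i|$ for all large $i$. So, for large
$j$, the ball $B(o,j/4)$ contains a $j$-seed with probability at least
$\frac12\P(|K_o|=\infty)$. By nonamenability, $B(o,j-1)$ contains at least
$|B(o,3j/4-1)|/|B(o,j/2)|\ge e^{c_1j}$ disjoint balls of radius $j/4$. The
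configurations in these balls are independent.
\qed

For the rest of the section, $\partial\Gamma$ is connected and has no local
cut points. Let $\varrho$ be a visual metric on $\partial\Gamma$ with
parameter $\eps$. There are constants $D_0,D_1$ with the following
properties. Every vertex is within $D_0$ of a geodesic ray from $o$. If
$\sigma,\sigma'$ are geodesic rays from $o$ with endpoints $\xi,\xi'$, then
\begin{eqnarray}
\varrho(\xi,\xi')\le e^{-\eps t}&\Longrightarrow&
d(\sigma(i),\sigma'(i))\le D_0\ \mbox{ for all }i\le t,\label{e:v1}\\
d(\sigma(t),\sigma'(t))\le2D_0&\Longrightarrow&
\varrho(\xi,\xi')\le D_1e^{-\eps t}.\label{e:v2}
\end{eqnarray}

\begin{thm}\label{t:M} (Section 3 and the proof of Corollary 1.2 in \cite{M})
The space $\partial\Gamma$ is path connected, and there is $L\ge1$ such
that, for all $z\in\partial\Gamma$ and $t>0$, any two points of
$\{t\le\varrho(\cdot,z)\le2t\}$ are joined by a path in
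$\{t/L\le\varrho(\cdot,z)\le2Lt\}$.
\end{thm}

Mackay used this property to construct Cantor sets of disjoint arcs. We
need a related lower bound for separating sets.

\begin{lemma}\label{l:sep}
Let $U,U'\subset\partial\Gamma$ be connected sets of diameter at least $r$,
and let $Z\subset\partial\Gamma$ be finite. If every path from $U$ to $U'$
meets one of the closed balls of radius $\rho$ centered in $Z$, then
$|Z|\ge(r/(10L\rho))^a$, where $a:=\log2/\log(20L^2)$.
\end{lemma}

\pf
We may assume that $Z$ is minimal with this property. It is nonempty. Let
$z\in Z$ and $2L\rho<t<r/2$. We claim that some $z'\in Z$ satisfies
$t/(2L)\le\varrho(z,z')\le3Lt$.

If not, the annulus $\{t/L\le\varrho(\cdot,z)\le2Lt\}$ misses all the
balls. By minimality, some path $\pi$ from $U$ to $U'$ meets the ball
centered at $z$ and no other. If $\pi$ starts at distance at least $t$ from
$z$, an initial piece of $\pi$ joins $U$ to the sphere
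$\{\varrho(\cdot,z)=t\}$ outside all the balls. Otherwise $U$ itself meets
this sphere, being connected and of diameter greater than $2t$. The same
holds for $U'$. Theorem \ref{t:M} now gives a path from $U$ to $U'$ that
misses all the balls, which is a contradiction.

Let $N(s)$ be the least number of points of $Z$ in a closed ball of radius
$s$ centered in $Z$. The claim gives $N(4Lt)\ge2N(t/(5L))$. That is,
$N(20L^2s)\ge2N(s)$ for $\rho\le s<r/(10L)$, and the lemma follows by
iteration.
\qed

\begin{lemma}\label{l:paths}
There is an integer $M\ge1$ such that the following holds for all large $j$
and all $1\le s\le e^j$. If $A,A'\subset B(o,j)$ have at least $s$ vertices
each, then $B(o,Mj)$ contains at least $s/(Mj)$ vertex-disjoint paths from
$A$ to $A'$.
\end{lemma}

\pf
Let $n:=mj$, where the integer $m>2$ is chosen below, and let $M>m$. By
Menger's theorem it suffices to join $A$ to $A'$ in $B(o,Mj)\setminus F$
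for an arbitrary vertex set $F$ with $|F|<s/(Mj)$. All rays below are
geodesic rays from $o$.

For $x\in B(o,j)$ choose a ray $\sigma_x$ and $t_x\le2j$ with
$d(x,\sigma_x(t_x))\le D_0$. Let $U_x\subset\partial\Gamma$ be the trace of
a path from the endpoint of $\sigma_x$, stopped on first reaching distance
$e^{-2\eps j}$ from that endpoint. For a ray $\sigma$ ending in $U_x$,
consider the path which goes along a geodesic from $x$ to $\sigma_x(t_x)$,
along $\sigma_x$ to $\sigma_x(2j)$, along a geodesic to $\sigma(2j)$, and
along $\sigma$ to $\sigma(n)$. We call it a descent from $x$.

By (\ref{e:v1}), every vertex $f$ of a descent from $x$ satisfies
$(o|f)_x\le2D_0$. Thus $x$ lies within a bounded distance of a fixed
geodesic from $o$ to $f$. So a given $f$ lies on descents from at most $cj$
vertices of $B(o,j)$, with $c$ independent of $m$. If $M\ge c$, there are
$x\in A$ and $x'\in A'$ all of whose descents avoid $F$.

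For each $f\in F$ that is within $D_0$ of $\sigma(n)$ for some ray
$\sigma$, let $z_f$ be the endpoint of one such ray. By (\ref{e:v2}), all
such rays end within $\rho:=D_1e^{-\eps n}$ of $z_f$. Choose $m$ so that
$(e^{-2\eps j}/(10L\rho))^a>e^j$ for large $j$. By Lemma \ref{l:sep}, some
path from $U_x$ to $U_{x'}$ stays at distance greater than $\rho$ from all
the $z_f$. Take points $\zeta_0\in U_x,\zeta_1,\dots,\zeta_l\in U_{x'}$ on
it with $\varrho(\zeta_i,\zeta_{i+1})\le e^{-\eps n}$, and rays $\sigma_i$
ending at $\zeta_i$. Geodesics from $\sigma_i(n)$ to $\sigma_{i+1}(n)$ have
length at most $D_0$, and therefore avoid $F$. Together with two descents,
they join $x$ to $x'$ in $B(o,n+D_0)\setminus F$.
\qed

The next lemma is proved by a standard exploration argument.

\begin{lemma}\label{l:abs}
Let $\Lambda$ be a finite graph with degrees at most $\Delta$, whose edges
are open independently, each with probability at least $\theta>0$. Let $C$
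be the cluster of a given vertex. For a vertex set $W$, let $W^m$ be the
set of vertices within distance $m$ of $W$ in $\Lambda$. Then, with
$\beta:=\theta/(4\Delta)$, for all $m\ge1$ and $n>0$,
$$
\P\left(C\cap W=\emptyset,\ |C\cap W^m|\ge n\right)\le m\exp(-\beta^mn/4).
$$
\end{lemma}

\pf
Let $Y$ be a vertex set. For each vertex of $Y^1\setminus Y$, designate one
edge joining it to $Y$. Explore $C$ one edge at a time, until all the edges
touching $C$ have been examined. If $|C\cap Y^1|\ge n$ and
$|C\cap Y|<\beta n$, then at least $n/2$ designated edges are examined and
fewer than $\Delta\beta n=\theta n/4$ of them are open. By the Chernoff
bound this has probability at most $e^{-\theta n/16}\le e^{-\beta n/4}$.
Apply this with $Y=W^{m-1-i}$ and with $\beta^in$ in place of $n$, for
$0\le i<m$.
\qed

For $k\ge j$, let $\UU_p(x;j,k)$ be the event that, in $\omega_p$, the ball
$B(x,j-1)$ contains a $j$-seed and any two $j$-seeds contained in $B(x,j)$
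are joined by an open path in $B(x,k)$. We improve the probability of this
event by raising $p$ slightly. Such sprinkling is used to merge clusters in
${\bf Z}^d$ in \cite{BT}.

\begin{prop}\label{p:boot}
Let $q\in(p_c,1)$. The following holds for all large $j$, with $J:=j^2$. If
$k\ge j$, $p\ge q$, $p+2/j\le p'\le1$ and
$\P(\UU_p(o;j,k)^c)\le e^{-j^3}$, then
$$
\P\left(\UU_{p'}(o;J,k+MJ)^c\right)\le e^{-J^3}.
$$
\end{prop}

\pf
Put $Y:=B(o,MJ)$, $\Lambda:=B(o,k+MJ)$ and $p_1:=p+1/j$. Components are
taken inside $\Lambda$. A component of $\omega_p$ is called marked if it
contains a $j$-seed lying in $B(x,j)$ for some $x\in Y$. The number $N$ of
marked components is at most $e^{2vMJ}$.

\smallskip
{\it Step 1: few marked components are mutually non-adjacent.}
If $\UU_p(x;j,k)$ holds for all $x\in Y$, then $N=1$, because
$B(x,j-1)\subset B(x',j)$ for neighbors $x,x'$. Hence
$$
\E[N(N-1)]\le e^{5vMJ}e^{-j^3}\le e^{-j^3/2}.
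$$
The event that a given vertex set is a marked component depends only on the
edges touching it. Let $f:=4j^3$, and group $2f$ disjoint and mutually
non-adjacent sets into $f$ pairs. By independence, the probability that
there are $2f$ mutually non-adjacent marked components is at most
$(\E[N(N-1)])^f\le e^{-2J^3}$.

\smallskip
{\it Step 2: after sprinkling, few components remain.}
Condition on an $\omega_p$ in which there are no $2f$ such components, and
let $r:=j^7$. By Tur\'an's theorem, among any $r$ marked components there
are at least $r^2/(8f)=j^{11}/32$ adjacent pairs. Each closed edge becomes
open in $\omega_{p_1}$ independently, with probability at least $1/j$. So
the conditional probability that some $r$ marked components lie in distinct
components of $\omega_{p_1}$ is at most
$$
N^re^{-j^{10}/32}\le\exp(2vMj^9-j^{10}/32)\le e^{-2J^3}.
$$
Let $\CC$ be the family of components of $\omega_{p_1}$ that contain a
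marked component. By Steps 1 and 2 and Lemma \ref{l:seed}, outside an event
of probability $3e^{-2J^3}$,
\begin{equation}\label{e:C}
|\CC|<r\quad\mbox{and every vertex of $Y$ is within distance $j$ of a
member of }\CC .
\end{equation}

{\it Step 3: large components merge.}
Condition on $\omega_{p_1}$ and assume (\ref{e:C}). Put $m:=2j+1$ and
$n:=\exp(j^{5/4})$. Apply Lemma \ref{l:abs}, with $\theta=1/j$, to the
component $C$ of $\omega_{p'}$ containing any vertex of $B(o,J)$ and to the
union $W$ of any subfamily of $\CC$. Outside an event of conditional
probability
$$
e^{vJ}\,2^r\,m\exp\left(-(4\Delta j)^{-m}n/4\right)\le e^{-2J^3},
$$
all such pairs $C,W$ satisfy
\begin{equation}\label{e:abs}
C\cap W=\emptyset\quad\Longrightarrow\quad|C\cap W^m|<n .
\end{equation}

Assume (\ref{e:abs}), and suppose that two $J$-seeds $A,A'\subset B(o,J)$
of $\omega_{p'}$ lie in different components $C,C'$. Let $W'$ be the union
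of the members of $\CC$ contained in $C$, and $W$ the union of the other
members. Then $C\cap W=C'\cap W'=\emptyset$, so
$$
Z:=(C\cap W^m)\cup(C'\cap(W')^m)
$$
has fewer than $2n$ vertices.

Every path $x_0,\dots,x_l$ in $Y$ from $A$ to $A'$ passes within distance
$j$ of $Z$. Indeed, if $d(x_l,W')\le j$, then $x_l\in Z$. Otherwise, by
(\ref{e:C}), there is a first index $i$ with $d(x_i,W)\le j$. If $i=0$,
then $x_0\in Z$. If $i>0$, then $x_{i-1}$ is within distance $j$ of a
vertex of $W'\subset C$, and this vertex belongs to $W^m$. All the
geodesics used here lie in $\Lambda$, since $k\ge j$.

Lemma \ref{l:paths} now gives $s(J)/(MJ)\le2ne^{vj}$. This is false for
large $j$, because $s(J)=\exp(j^{4/3})$. Finally, by Lemma \ref{l:seed},
$B(o,J-1)$ contains a $J$-seed outside an event of probability $e^{-2J^3}$.
The total error is at most $5e^{-2J^3}\le e^{-J^3}$.
\qed

\begin{thm}\label{t:LU}
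Assume (A). There is a perfect square $j_0>1$ such that, with
$j_{n+1}:=j_n^2$,
$$
\P\left(\UU_p(o;j_n,2Mj_n)^c\right)\le e^{-j_n^3}
\qquad\mbox{for all large }n .
$$
\end{thm}

\pf
Fix $q\in(p_u,p)$. As $k\to\infty$, the events $\UU_q(o;j,k)^c$ decrease to
the event that $B(o,j-1)$ contains no $j$-seed or that two $j$-seeds in
$B(o,j)$ lie in different clusters. The infinite cluster of $\omega_q$ is
unique. So in the second case, some vertex of $B(o,j)$ lies in a finite
cluster with at least $s(j)$ vertices. By Theorem \ref{t:HH} and Lemma
\ref{l:seed}, the limiting probability is less than $e^{-j^3}$ for large
$j$.

Take a square $j_0$ so large that this bound and Proposition \ref{p:boot}
hold for all $j\ge j_0$, and that $\sum_n2/j_n\le p-q$. Take $r_0\ge j_0$
with $\P(\UU_q(o;j_0,r_0)^c)\le e^{-j_0^3}$. Put $p_0:=q$,
$p_{n+1}:=p_n+2/j_n$ and $r_{n+1}:=r_n+Mj_{n+1}$. By induction,
$\P(\UU_{p_n}(o;j_n,r_n)^c)\le e^{-j_n^3}$ for all $n$. Applying
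Proposition \ref{p:boot} to this bound with $p$ as the upper parameter
gives $\P(\UU_p(o;j_{n+1},r_{n+1})^c)\le e^{-j_{n+1}^3}$. It remains to
note that $r_n\le2Mj_n$ for large $n$.
\qed

\section{Good points on geodesic rays}

We now fix $p$ and look for points around which $\omega_p$ is well behaved
at all scales. They have to be found on all rays at once. With $\alpha_0$
as in Lemma \ref{l:iso}, put
$$
\alpha:=\frac{\alpha_0}{4\Delta+10},\qquad
\eta:=\frac{\alpha_0}{4\Delta+4}.
$$
A vertex set is {\it open-connected} if the restriction of $\omega_p$ to it
is connected.

\begin{defn}
Given $k_0\ge2$, a vertex $y$ of $X$ is good if the following two
conditions hold.
\begin{description}
\item{(G1)} For every $k\ge2$, each finite open-connected set $S$ that
meets $B(y,k)$ and has $|S|\ge k/\alpha$ satisfies
$|\partial S|\ge\alpha|S|/2$.
\item{(G2)} For every $k\ge k_0$, any two vertices of $B(y,k)$ that belong
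to the same infinite cluster are joined by an open path of length at most
$\exp(k^{9/10})$.
\end{description}
\end{defn}

\begin{lemma}\label{l:G1}
Let $p\in(p_c,1)$. Almost surely, for all large $N$, every geodesic of
length $N$ from $o$ has at least $2\eta N$ vertices satisfying (G1).
\end{lemma}

\pf
Call a finite nonempty open-connected set $S$ a trap if
$b(S)\le\alpha|S|$. Call $y$ trapped if $d(y,S)\le\alpha|S|$ for some trap
$S$. If $y$ is not trapped, a set $S$ as in (G1) is not a trap, so
$|\partial S|>\alpha|S|-1\ge\alpha|S|/2$. Thus it suffices to count the
vertices that are not trapped.

Let $\gamma(0),\dots,\gamma(N)$ be a geodesic from $o$. For each trapped
$\gamma(t)$ choose a trap $S_t$ with $d(\gamma(t),S_t)\le\alpha|S_t|$.
Selecting greedily in order of decreasing size, we obtain a disjoint
subfamily such that each $S_t$ meets a selected trap $S_t^*$ with
$|S_t^*|\ge|S_t|$. Let $T_t$ be the union of $S_t$ and a shortest path from
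$\gamma(t)$ to $S_t$. Then $b(T_t)\le(\Delta+2)\alpha|S_t^*|$.

We build a set $U$, starting from $t=0$. If $\gamma(t)$ is not trapped, add
it to $U$ and move to $t+1$. Otherwise let $t'$ be the last index with
$S_{t'}^*=S_t^*$, add $T_t\cup S_t^*\cup T_{t'}$ to $U$, and move to
$t'+1$. Stop after passing $N$.

The set $U$ is connected in $X$ and contains $o$ and $\gamma(N)$, so
$|U|>N$. Each selected trap is used at most once, and these traps are
disjoint. If $n$ vertices of $\gamma$ are not trapped, then for large $N$
Lemma \ref{l:iso} gives
$$
\alpha_0|U|\le b(U)\le(2\Delta+5)\alpha|U|+(\Delta+1)n
=\frac{\alpha_0}2|U|+(\Delta+1)n .
$$
Hence $n\ge2\eta N$.
\qed

\begin{lemma}\label{l:sparse}
For every $R\ge1$ there is $\lambda=\lambda(R,\eta,\Delta)$ with the
following property. Suppose that for each vertex $y$ and each $k$ in a set
of positive integers, $\BB(y,k)$ is an event that depends only on the edges
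of $B(y,Rk)$ and has probability at most $e^{-\lambda k}$. Then almost
surely, for all large $N$, every geodesic of length $N$ from $o$ has at
most $\eta N$ vertices $y$ for which some $\BB(y,k)$ occurs.
\end{lemma}

\pf
Suppose that a given geodesic has more than $\eta N$ such vertices, and
choose one value of $k$ for each. Select greedily, in order of decreasing
$k$, pairs $(y_i,k_i)$ for which the balls $B(y_i,Rk_i)$ are disjoint. Each
of the vertices is within $2Rk_i$ of some $y_i$, so $5R\sum_ik_i\ge\eta N$.
Events in disjoint balls are independent. Summing over geodesics and over
selected families, we bound the probability of the exceptional event by
$$
\Delta^Ne^{-\lambda\eta N/(10R)}
\Big(1+\sum_{k\ge1}e^{-\lambda k/2}\Big)^{N+1}.
$$
This is summable in $N$ when $\lambda$ is large.
\qed

\begin{thm}\label{t:good}
Assume (A) or (B). There is $k_0$ such that almost surely, for all large
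$N$, every geodesic of length $N$ from $o$ has at least $\eta N$ good
vertices.
\end{thm}

\pf
In view of Lemma \ref{l:G1}, it is enough to find events as in Lemma
\ref{l:sparse} such that (G2) holds at $y$ whenever (G1) holds at $y$ and
no $\BB(y,k)$ occurs.

\smallskip
{\it Case (A).} Put $\rho_n:=j_n^{5/2}$. Let $\BB(y,\rho_n)$ be the event
that $\UU_p(x;j_n,2Mj_n)$ fails for some $x\in B(y,\rho_n)$. For large $n$
this event depends only on $B(y,2\rho_n)$, and by Theorem \ref{t:LU} its
probability is at most $\exp(v\rho_n-\rho_n^{6/5})$. So Lemma
\ref{l:sparse} applies to these events for $n\ge n_0$, if $n_0$ is large.

Suppose that none of them occurs and that $y$ satisfies (G1). Let $k$ be
large and $t:=\lceil k/\alpha\rceil$. Choose $n\ge n_0$ with
$\rho_{n-1}<k+t\le\rho_n$. Then $j:=j_n=\rho_{n-1}^{4/5}<(k+t)^{4/5}$.

Let $u\in B(y,k)$ lie in an infinite cluster, and let $V_i$ be the ball of
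radius $i$ about $u$ in that cluster. Since $|V_i|>i$, condition (G1) gives
$$
|V_{t+j}|\ge\Big(1+\frac\alpha{2\Delta}\Big)^j|V_t|\ge s(j)|V_t| .
$$
The balls of radius $j$ in the cluster with centers in $V_t$ cover
$V_{t+j}$. So one of them, with center $z\in V_t\subset B(y,k+t)$, is a
$j$-seed contained in $B(z,j)$. For a second vertex $w\in B(y,k)$ in the
cluster we obtain $z'$ in the same way.

Join $z$ to $z'$ by a path of length at most $2(k+t)$ in $B(y,k+t)$. For
each vertex $x$ of this path, $\UU_p(x;j,2Mj)$ holds, so we can choose a
$j$-seed in $B(x,j-1)$. Consecutive seeds lie in a common ball $B(x,j)$.
Any two vertices of seeds in that ball are joined by an open path of length
at most $|B(x,2Mj)|$. Therefore $u$ and $w$ are joined by an open path of
length at most
$$
2t+(2k+2t+2)\exp\big(2vM(k+t)^{4/5}\big)\le\exp(k^{9/10}).
$$

{\it Case (B).} We use the cycle space argument of Tim\'ar \cite{T}. Since
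$\Gamma$ is finitely presented, there is $\ell$ such that every finite
cycle of $X$ is a sum modulo two of cycles of length at most $\ell$. Call
two edges linked if they lie on a common cycle of length at most $\ell$.
Each edge is linked to at most $\Delta'$ edges, for some constant
$\Delta'$.

Let $\BB(y,k)$ be the event that some set of $k$ closed edges is connected
by links and contains an edge of $B(y,k)$. This event depends only on
$B(y,(\ell+1)k)$, and its probability is at most
$\Delta e^{vk}(e\Delta'(1-p))^k$. By Lemma \ref{l:iso}, $\eta$ can be kept
fixed for $p$ near one. So we can choose $p_*\in(p_c,1)$ such that Lemma
\ref{l:sparse} applies for all $p\ge p_*$.

Suppose that $\BB(y,k)$ does not occur. Let $u\ne w$ in $B(y,k)$ be joined
by a simple open path $\pi$, and let $\gamma$ be a simple path from $u$ to
$w$ in $B(y,k)$ of length at most $2k$. Let $Z$ be the set of closed edges
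that are connected to a closed edge of $\gamma$ by a chain of linked closed
edges. Then $|Z|\le2k^2$.

Write $\gamma+\pi$ as a sum of cycles of length at most $\ell$, and let
$\tau$ be the sum of those cycles that contain an edge of $Z$. Every closed
edge of $\gamma+\tau$ belongs to $Z$. But $\gamma+\tau$ agrees with $\pi$
on $Z$, so it has no closed edge. Its vertices of odd degree are $u$ and
$w$. It therefore contains an open path from $u$ to $w$, of length at most
$2k+2\Delta'k^2$. This proves (G2).
\qed

\section{Green function estimates at good points}

This section is deterministic. We fix a configuration, an infinite cluster
$K$ and a good vertex $y$, which need not belong to $K$. The constants do
not depend on any of these. We write $|x|:=d(y,x)$ and
$(x|z):=(x|z)_y$.

Let $\deg(x)$ be the degree in $K$. The weight of a path $x_0,\dots,x_n$ in
$K$ is $\prod_{i<n}1/\deg(x_i)$, and $G(u,w)$ is the total weight of the
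paths from $u$ to $w$. The function $G(u,w)/\deg(w)$ is symmetric. If
$F(u,w)$ is the probability of ever reaching $w$ from $u$, then
$G(u,w)=F(u,w)G(w,w)$.

The first lemma is a gauge estimate, which takes the place of the missing
spectral gap. The removal of the set $I$ in its proof follows Vir\'ag
\cite{V}.

\begin{lemma}\label{l:gauge}
Let $2\le k\le k'$, $u\in K\cap B(y,k)$ and $w\in K\cap B(y,k')$. Then
$G(u,w)\le c_1k'$. For $T\ge k/\alpha$, the paths from $u$ to $w$ that
visit at least $T$ distinct vertices have total weight at most
$c_1k'e^{-c_2T}$.
\end{lemma}

\pf
It suffices to consider the paths contained in a finite set
$\Lambda\subset K$ containing $u$ and $w$, with constants independent of
$\Lambda$. Put $a:=\alpha/4$. Let $I\subset\Lambda$ maximize
$a|I|-|\partial I|$, and put $O:=K\setminus I$.

Removing a component $I'$ from $I$ cannot increase this quantity, so
\begin{equation}\label{e:I}
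|\partial I'|\le a|I'| .
\end{equation}
By (G1), the components of $I$ that meet $B(y,k')$ have fewer than
$k'/\alpha$ vertices.

Adding a set $S\subset\Lambda\setminus I$ to $I$ cannot increase the
quantity either. Hence at least $a|S|$ edges of $K$ join $S$ to
$O\setminus S$. For $f$ vanishing outside $\Lambda$, let
$\EE(f):=\sum(f(x)-f(x'))^2$, the sum being over the edges $\{x,x'\}$ of
$K$. Integrating over the level sets of $f^2$ in $O$ and using the
Cauchy--Schwarz inequality, we get
$$
a\sum_Of^2\le\sum_{\{x,x'\}\subset O}|f(x)^2-f(x')^2|
\le\EE(f)^{1/2}\Big(2\Delta\sum_Of^2\Big)^{1/2}.
$$
That is,
\begin{equation}\label{e:hardy}
\frac{a^2}{2\Delta}\sum_Of^2\le\EE(f).
\end{equation}
Each of $u,w$ is joined to $O$ by a path in $K$ of length at most
$k'/\alpha$. Together with (\ref{e:hardy}), this gives
\begin{equation}\label{e:point}
f(u)^2+f(w)^2\le ck'\EE(f).
\end{equation}

Choose $\theta>0$ with $\Delta(1-e^{-\theta})\le a^2/(4\Delta)$. Let $P$ be
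the adjacency matrix of $K$ restricted to $\Lambda$, and let $H$ be the
diagonal matrix with entries $\deg(x)e^{-\theta1_O(x)}$. By
(\ref{e:hardy}),
\begin{equation}\label{e:form}
\langle f,(H-P)f\rangle=\EE(f)-(1-e^{-\theta})\sum_{x\in O}\deg(x)f(x)^2
\ge\frac12\EE(f).
\end{equation}
So $H-P$ is positive definite. The symmetric matrix $H^{-1/2}PH^{-1/2}$ has
nonnegative entries and all its eigenvalues are less than one, so its
spectral radius is less than one. Thus
$(H-P)^{-1}=\sum_n(H^{-1}P)^nH^{-1}$.

By (\ref{e:point}) and (\ref{e:form}), the diagonal entries of $(H-P)^{-1}$
at $u$ and $w$ are at most $2ck'$. By positive definiteness, the same bound
holds for the entry at $(u,w)$. Writing $N(\pi)$ for the number of visits
of a path $\pi$ to $O$, we obtain
\begin{equation}\label{e:gauge}
\sum_{\pi:\,u\to w,\ \pi\subset\Lambda}{\rm weight}(\pi)\,e^{\theta N(\pi)}
=\deg(w)(H-P)^{-1}(u,w)\le c_1k' .
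\end{equation}
This proves the first assertion.

Suppose that $\pi$ visits at least $T$ distinct vertices. Let $S$ be the
union of $\pi$ and the components of $I$ that it meets. This set is
open-connected and contains $u$. By (G1) and (\ref{e:I}),
$$
2a|S|\le|\partial S|\le a|S|+\Delta N(\pi).
$$
So $N(\pi)\ge aT/\Delta$, and the second assertion follows from
(\ref{e:gauge}).
\qed

We now fix $D\ge0$ and $u_0,w_0\in K$ with $(u_0|w_0)\le D$, and define
$$
U:=\{x\in K:(x|u_0)\ge|x|/2\},\qquad W:=\{x\in K:(x|w_0)\ge|x|/2\}.
$$
Note that $u_0\in U$ and $w_0\in W$.

\begin{lemma}\label{l:step}
There is $k_1=k_1(D)\ge k_0$ with the following property. Let $u\in U$ and
$w\in W$, and suppose that $k:=|u|\ge\max\{|w|,k_1\}$. Then there is a
nonempty set $Z\subset U\cap B(y,k/3)$ such that the paths from $u$ to $w$
that avoid $Z$ have total weight at most $2^{-k}G(u,w)$. The same holds
with $U$ and $W$ interchanged.
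\end{lemma}

\pf
Since $(w|w_0)\ge|w|/2\ge(u_0|w)/2$, inequality (\ref{e:hyp}) gives
$(u_0|w)\le2D+2\delta$. Since $(u|u_0)\ge k/2$ is large, it then gives
$(u|w)\le2D+3\delta$.

We have $|u_0|\ge k/2$. Let $z_0$ be the vertex with
$|z_0|=\lfloor k/4\rfloor$ on a geodesic from $y$ to $u_0$, and put
$Z:=K\cap B(z_0,k/100)$. For $z\in Z$ we have $|z|\le k/3$ and
$(z|u_0)\ge|z_0|-k/100\ge k/6$. So $Z\subset U\cap B(y,k/3)$. By
(\ref{e:hyp}), $(u|z_0)\ge|z_0|-\delta$, and therefore
$$
(u|w)_{z_0}=(u|w)+|z_0|-(u|z_0)-(w|z_0)\le2D+4\delta .
$$

Let $x_0,\dots,x_l$ be a simple path in $K\setminus Z$ from $u$ to $w$.
Then $(x_i|x_{i+1})_{z_0}\ge k/100-1$ for all $i$. Iterating (\ref{e:hyp})
gives
$$
2D+4\delta\ge(u|w)_{z_0}\ge k/100-1-\delta\lceil\log_2l\rceil ,
$$
so $l\ge e^{c_3k}$ for large $k$. Thus every path from $u$ to $w$ that
avoids $Z$ visits at least $e^{c_3k}$ distinct vertices. By Lemma
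\ref{l:gauge}, these paths have total weight at most
$c_1k\exp(-c_2e^{c_3k})$.

On the other hand, (G2) gives $G(u,w)\ge\Delta^{-\exp(k^{9/10})}$. The
ratio of these two bounds is at most $2^{-k}$ for large $k$. In particular
$Z$ is nonempty.
\qed

The next theorem is Ancona's inequality at a good point. We derive it from
Lemma \ref{l:step} by the induction on scales introduced by Gou\"ezel and
Lalley \cite{GL}.

\begin{thm}\label{t:ancona}
For every $D\ge0$ there is $c>1$ with the following property. If $y$ is
good, $K$ is an infinite cluster and $u_0,w_0\in K$ satisfy
$(u_0|w_0)_y\le D$, then $K\cap B(y,k_1)$ is nonempty, and for every vertex
$y'$ in it,
$$
c^{-1}\,G(u_0,y')\,G(y',w_0)\ \le\ G(u_0,w_0)\ \le\
c\,G(u_0,y')\,G(y',w_0).
$$
\end{thm}

\pf
Start from $(u_0,w_0)$. As long as the point farther from $y$ is at
distance at least $k_1$, replace it by a point of the set $Z$ from Lemma
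\ref{l:step}. This procedure ends in $B(y,k_1)$, so $K$ meets this ball.

By Lemma \ref{l:gauge}, $G(y',y')\le c_1k_1$. The lower bound follows,
since $G(u_0,w_0)\ge F(u_0,y')G(y',w_0)$.

For the upper bound put
$$
Q(u,w):=\frac{G(u,w)}{G(u,y')G(y',w)} .
$$
This function is symmetric. Let $u,w,k,Z$ be as in Lemma \ref{l:step}, and
let $\nu(z)$ be the probability that the walk from $u$ first enters $Z$ at
$z$. Then
$$
(1-2^{-k})G(u,w)\le\sum_{z\in Z}\nu(z)G(z,w)
\qquad\mbox{and}\qquad
\sum_{z\in Z}\nu(z)G(z,y')\le G(u,y').
$$
Hence
$$
Q(u,w)\le(1-2^{-k})^{-1}\max_{z\in Z}Q(z,w).
$$
Run the procedure above, always choosing a maximizing $z$. Each step
divides the distance from $y$ of one of the two points by at least three,
so each value of $k$ occurs at most twice. We end with
$u,w\in K\cap B(y,k_1)$ such that
$$
Q(u_0,w_0)\le Q(u,w)\prod_{k\ge1}(1-2^{-k})^{-2}.
$$
By Lemma \ref{l:gauge} and (G2),
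$Q(u,w)\le c_1k_1\Delta^{2\exp(k_1^{9/10})}$.
\qed

\section{Martin boundary of the infinite clusters}

We combine Theorems \ref{t:good} and \ref{t:ancona}. As in Ancona's
argument \cite{A}, the Green function estimate is needed only along a
sequence of points tending to each boundary point.

\begin{thm}\label{t:martin}
Assume (A) or (B). Almost surely, the following holds for every infinite
cluster $K$ and every $x_0\in K$. For each $\xi$ in the limit set of $K$,
the limit
$$
h_\xi(x):=\lim_{K\ni w\to\xi}\frac{G(x,w)}{G(x_0,w)},\qquad x\in K,
$$
exists and is a minimal positive harmonic function. Distinct points $\xi$
give distinct functions. The identity of $K$ extends to a homeomorphism
from the closure of $K$ in $X\cup\partial\Gamma$ onto the Martin
compactification of $K$.
\end{thm}

\pf
Fix a configuration satisfying the conclusion of Theorem \ref{t:good}. By
Lemma \ref{l:gauge}, $K$ is transient. Let $\xi$ be in its limit set, and
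let $\gamma$ be a geodesic ray from $o$ to $\xi$. There are good vertices
$y_m=\gamma(t_m)$ with $t_m\to\infty$.

We say that $x$ is behind $y_m$ if $(x|y_m)_o<t_m-2\delta$, or equivalently
$(o|x)_{y_m}>2\delta$. Each $x$ is behind $y_m$ for all large $m$, and we
may assume that $x_0$ is behind all the $y_m$. For fixed $m$ and $w$ close
enough to $\xi$, inequality (\ref{e:hyp}) gives $(w|y_m)_o\ge t_m-\delta$,
that is, $(o|w)_{y_m}\le\delta$. Using (\ref{e:hyp}) again, we get
$(x|w)_{y_m}\le2\delta$ for every $x$ behind $y_m$. So Theorem
\ref{t:ancona} applies with $D=2\delta$. Choose $z_m\in K\cap B(y_m,k_1)$.
Then $z_m\to\xi$.

Every sequence in $K$ tending to $\xi$ has a subsequence along which
$G(\cdot,w)/G(x_0,w)$ converges pointwise. Let $h$ be such a limit. It is
positive and harmonic, and $h(x_0)=1$. By Theorem \ref{t:ancona} and the
bound $G(z_m,z_m)\le c_1k_1$, for all $x\in K$ behind $y_m$ we have
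\begin{equation}\label{e:h1}
c^{-1}\frac{G(x,z_m)}{G(x_0,z_m)}\le h(x)\le c\,\frac{G(x,z_m)}{G(x_0,z_m)}
\end{equation}
and
\begin{equation}\label{e:h2}
h(x)\le c\,F(x,z_m)\,h(z_m),
\end{equation}
where $c$ does not depend on $x$ or $m$.

\smallskip
{\it Minimality.} Every nonnegative harmonic function $g$ satisfies
$g(x)\ge F(x,z_m)g(z_m)$. By (\ref{e:h2}),
$$
\limsup_{m\to\infty}\frac{g(z_m)}{h(z_m)}\le c\inf_K\frac gh .
$$
Let $f$ be harmonic with $0\le f\le h$, and put $\varphi:=f/h$. Taking
$g=f-(\inf\varphi)h$ gives $\varphi(z_m)\to\inf\varphi$. Taking
$g=(\sup\varphi)h-f$ gives $\varphi(z_m)\to\sup\varphi$. So $\varphi$ is
constant and $h$ is minimal.

\smallskip
{\it Convergence.} By (\ref{e:h1}), the ratio of any two limits at $\xi$ is
at most $c^2$. They are minimal and agree at $x_0$, so they are equal. Thus
$h_\xi$ is well defined.

\smallskip
{\it Injectivity.} Let $\zeta\ne\xi$ be in the limit set, with
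corresponding sequences $y_l'$ and $z_l'$. The products $(z_l'|y_m)_o$ are
bounded uniformly in $l$ and $m$. So for one large $m$, all the $z_l'$ are
behind $y_m$. By (\ref{e:h1}),
$$
\sup_lh_\xi(z_l')\le c\,\frac{G(z_m,z_m)}{G(x_0,z_m)}<\infty .
$$
Every path from $z_l'$ to $x_0$ visits at least $d_l:=d(z_l',x_0)$ distinct
vertices. Apply Lemma \ref{l:gauge} at the good vertex $y_l'$, with $k=k_1$
and $k'=k_1+d_l$. For large $l$ we obtain
$$
F(x_0,z_l')\le G(x_0,z_l')\le\Delta\,G(z_l',x_0)
\le\Delta c_1(k_1+d_l)e^{-c_2d_l},
$$
which tends to zero. Inequality (\ref{e:h2}) for $h_\zeta$ at $x=x_0$ then
shows that $h_\zeta(z_l')\to\infty$. Hence $h_\zeta\ne h_\xi$.

\smallskip
Since the limit exists at each point of the limit set, the identity of $K$
extends to a continuous map from the closure of $K$ to the Martin
compactification. This map is injective, and its image is compact and
dense. It is therefore a homeomorphism.
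\qed

\begin{corollary}\label{c:all}
Assume (A), or assume (B) and $p>p_u$. Almost surely, the Martin boundary
of the infinite cluster $K$ is $\partial\Gamma$, and every positive
harmonic function $f$ on $K$ has the representation
$$
f(x)=\int_{\partial\Gamma}h_\xi(x)\,\mu(d\xi),\qquad x\in K,
$$
for a unique finite Borel measure $\mu$ on $\partial\Gamma$.
\end{corollary}

\pf
Changing finitely many edges changes the union of the infinite clusters by
a finite set. By Kolmogorov's zero-one law, applied to a countable base of
$\partial\Gamma$, the limit set of $K$ is almost surely equal to a
deterministic closed set. This set is nonempty and $\Gamma$-invariant.
Since $\Gamma$ acts minimally on $\partial\Gamma$, it is all of
$\partial\Gamma$. The representation follows from Theorem \ref{t:martin}
and the Poisson--Martin representation theorem (Section 24 of \cite{W}).
\qed

\begin{remark}{\rm
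Lemma \ref{l:G1} holds for every non-elementary hyperbolic group and every
$p\in(p_c,1)$. Assumptions (A) and (B) are used only to obtain (G2). To
extend Theorem \ref{t:martin} to another value of $p$, it would suffice to
show that every geodesic ray from $o$ has infinitely many points at which
both (G1) and (G2) hold.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{A} A. Ancona, Positive harmonic functions and hyperbolicity. In
{\it Potential Theory, Surveys and Problems}, Lecture Notes in Math.
{\bf 1344}, Springer, 1988, 1--23.

\bibitem{ABGN} O. Angel, M. T. Barlow, O. Gurel-Gurevich and A. Nachmias,
Boundaries of planar graphs, via circle packings. {\it Ann. Probab.}
{\bf 44} (2016), 1956--1984.

\bibitem{BB} E. Babson and I. Benjamini, Cut sets and normed cohomology
with applications to percolation. {\it Proc. Amer. Math. Soc.} {\bf 127}
(1999), 589--597.

\bibitem{Ba} M. T. Barlow, Random walks on supercritical percolation
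clusters. {\it Ann. Probab.} {\bf 32} (2004), 3024--3084.

\bibitem{BLS} I. Benjamini, R. Lyons and O. Schramm, Percolation
perturbations in potential theory and random walks. In {\it Random Walks
and Discrete Potential Theory}, Cambridge Univ. Press, 1999, 56--84.

\bibitem{BT} I. Benjamini and V. Tassion, Homogenization via sprinkling.
{\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 53} (2017), 997--1005.

\bibitem{Bo} B. H. Bowditch, Cut points and canonical splittings of
hyperbolic groups. {\it Acta Math.} {\bf 180} (1998), 145--186.

\bibitem{BH} M. R. Bridson and A. Haefliger, {\it Metric Spaces of
Non-Positive Curvature}. Springer, 1999.

\bibitem{CP} D. Chen and Y. Peres, Anchored expansion, percolation and
speed (with an appendix by G. Pete). {\it Ann. Probab.} {\bf 32} (2004),
2978--2995.

\bibitem{Go} S. Gou\"ezel, Martin boundary of random walks with unbounded
jumps in hyperbolic groups. {\it Ann. Probab.} {\bf 43} (2015), 2374--2404.

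\bibitem{GL} S. Gou\"ezel and S. P. Lalley, Random walks on co-compact
Fuchsian groups. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 46} (2013),
129--173.

\bibitem{HP} O. H\"aggstr\"om and Y. Peres, Monotonicity of uniqueness for
percolation on Cayley graphs: all infinite clusters are born
simultaneously. {\it Probab. Theory Related Fields} {\bf 113} (1999),
273--285.

\bibitem{HH} J. Hermon and T. Hutchcroft, Supercritical percolation on
nonamenable graphs: isoperimetry, analyticity, and exponential decay of the
cluster size distribution. {\it Invent. Math.} {\bf 224} (2021), 445--486.

\bibitem{M} J. M. Mackay, Spaces and groups with conformal dimension
greater than one. {\it Duke Math. J.} {\bf 153} (2010), 211--227.

\bibitem{S1} K. Sakamoto, Dimension formula for harmonic measures in
invariant random graphs on Gromov hyperbolic spaces. arXiv:2403.11406.

\bibitem{S2} K. Sakamoto, Continuity for random walks in hyperbolic
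percolation: drift, entropy, and dimension. arXiv:2609.08519.

\bibitem{T} \'A. Tim\'ar, Cutsets in infinite graphs. {\it Combin. Probab.
Comput.} {\bf 16} (2007), 159--166.

\bibitem{V} B. Vir\'ag, Anchored expansion and random walk. {\it Geom.
Funct. Anal.} {\bf 10} (2000), 1588--1605.

\bibitem{W} W. Woess, {\it Random Walks on Infinite Graphs and Groups}.
Cambridge Univ. Press, 2000.

\end{thebibliography}

\end{document}
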